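\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\bX}{\mathbb X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\End}{\mathrm{End}}

\title{A uniform Andr\'e--Pink--Zannier theorem in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a uniform Andr\'e--Pink--Zannier theorem for function field-valued points of $\cA_g$ with big monodromy. A subvariety containing no component of the central leaf of such a point meets its prime-to-$p$ Hecke orbit in a number of points bounded in terms of $g$ and the degree. The bound does not depend on the point, the field, the Newton polygon or the characteristic. For ordinary points we allow all isogenies. Consequently, an ordinary abelian variety of dimension $g\geq4$ with big monodromy is isogenous to at most $C(g)$ Jacobians, up to Frobenius twist.
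\end{abstract}

\section{Introduction}

The Andr\'e--Pink--Zannier conjecture is the analogue of the Mordell--Lang conjecture for Shimura varieties, with a Hecke orbit in place of a subgroup of finite rank. Lam and Shankar \cite{LS} recently proved a case of it in characteristic $p$: the prime-to-$p$ Hecke orbit of an ordinary function field-valued point with big monodromy meets a proper subvariety in a finite set. Their argument gives no bound on this set as the point varies. By analogy with uniform Mordell--Lang, one should ask whether its size is controlled by the degree of the subvariety alone. We show that it is for Siegel modular varieties, in all Newton strata and all positive characteristics at once.

Fix $g\geq1$ and $n\geq3$, and put $d=g(g+1)/2$. Let $\cA$ be the moduli scheme over $\Z[1/n]$ of principally polarized abelian varieties of dimension $g$ with level $n$ structure. We fix an immersion of $\cA$ in a projective space. Throughout, $\Omega$ is an arbitrary algebraically closed field of characteristic $p\nmid n$, $p>0$, and $k=\overline{\F}_p\subset\Omega$. A closed subset $V\subset\cA_\Omega$ has \emph{complexity at most $\delta$} if it is the zero set of forms of degree $\delta$. This holds if its projective closure has degree at most $\delta$.

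\begin{defn}
For $x\in\cA(\Omega)$, let $K_x$ be the separable closure of $k(x)$ in $\Omega$. The point $x$ has \emph{big monodromy} if $\mathrm{Gal}(K_x/k(x))$ has Zariski dense image in $\Sp(V_\ell A_x)$ for every prime $\ell\neq p$.
\end{defn}

It suffices to check this for one $\ell$; see \cite[\S2.1]{LS}. The condition is invariant under isogeny and forces $\End(A_x)=\Z$, so isogenies automatically respect polarizations up to a scalar. Let $I(x)\subset\cA(\Omega)$ be the isogeny class of $x$, and let $H(x)\subset I(x)$ be its prime-to-$p$ Hecke orbit. The orbit lies in the \emph{central leaf} $\cC(x)$. This is the locus of points whose $p$-divisible group is isomorphic to that of $x$, compatibly with polarizations up to $\Z_p^\times$. For ordinary $x$ it is the ordinary locus.

\begin{theorem}\label{thm:A}
For every $\delta$ there is a constant $C$, depending only on $\delta$ and the embedded scheme $\cA$, with the following property. Let $x\in\cA(\Omega)$ have big monodromy. Let $V\subset\cA_\Omega$ have complexity at most $\delta$ and contain no irreducible component of $\cC(x)$. Then
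\[
\#\big(V\cap H(x)\big)\leq C .
\]
\end{theorem}

The hypothesis on $V$ is necessary, as Hecke orbits are dense in leaves. The subvariety $V$ need not be defined over $k$. Theorem \ref{thm:A} also gives a uniform version of Mazur's algebraic equidistribution, as considered in \cite{LS}. The least degree of a hypersurface which passes through $N$ points of $H(x)$, and contains no component of $\cC(x)$, tends to infinity with $N$, uniformly in $x$ and $p$.

Once $p$-power isogenies are allowed, even finiteness fails: a subvariety defined over $\F_p$ contains all Frobenius twists $y^{(p^m)}$, $m\in\Z$, of each of its points. We therefore normalize. Call $y\in I(x)$ \emph{primitive} if it lies in $\cA(K_x)$ but not in $\cA(K_x^p)$. All points of $H(x)$ are primitive, since prime-to-$p$ correspondences are \'etale. If $x$ is ordinary, every $y\in I(x)$ is defined over the perfect closure of $K_x$. As $\bigcap_m K_x^{p^m}=k$, exactly one Frobenius twist of $y$ is then primitive.

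\begin{theorem}\label{thm:B}
For every $\delta$ there is a constant $C$, depending only on $\delta$ and the embedded scheme $\cA$, with the following property. Let $x\in\cA(\Omega)$ be ordinary with big monodromy. Let $V\subset\cA_\Omega$ have complexity at most $\delta$ and dimension less than $d$. Then $V$ contains at most $C$ primitive points of $I(x)$.
\end{theorem}

Our constants are not explicit. We treat only Siegel modular varieties, whereas \cite{LS} allows simple Shimura varieties of Hodge type. Like that paper, we require big monodromy.

\subsection{An application: counting isogenous Jacobians}

Lam and Shankar deduce from their theorem that a prime-to-$p$ isogeny class as above contains finitely many Jacobians. We can bound the number of Jacobians in the whole isogeny class by a function of the genus.

\begin{corollary}\label{cor:jac}
For every $g\geq4$ there is a constant $C(g)$ with the following property. Let $A$ be an ordinary abelian variety of dimension $g$ with big monodromy, over an algebraically closed field of any positive characteristic. Then, up to isomorphism and Frobenius twist, at most $C(g)$ smooth projective curves have Jacobian isogenous to $A$.
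\end{corollary}

Indeed, the closure of the Torelli locus in $\cA$ is flat over $\Z[1/n]$. Its fibers have bounded complexity, have dimension $3g-3<d$, and are stable under Frobenius. Now apply Theorem \ref{thm:B} with $n=3$ and $n=4$, together with Torelli's theorem.

For non-ordinary $A$, Theorem \ref{thm:A} similarly bounds the number of Jacobians in the prime-to-$p$ isogeny class, unless the closed Torelli locus contains a component of the leaf of $A$. By Proposition \ref{prop:large}, this proviso is unnecessary when $p$ is large in terms of $g$.

\subsection{Outline of the proofs}

We first fix $p$, and induct on the dimension of $V$.
\begin{enumerate}
\item A positive-dimensional subvariety of a leaf through a point with big monodromy has open monodromy in the Igusa tower. This uses D'Addezio's parabolicity theorem and a transcendence theorem of Waldschmidt.
\item At points of the Igusa tower, all functions can be expanded in a single set of deformation coordinates. We show that the expansions at boundedly many general points of $V$ generate those at all other points, uniformly in families.
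\item The points of $H(x)$ all define the same arc in these coordinates. If $V$ contains enough of them, it contains this arc placed at every point of a component of its Igusa tower.
\item Endomorphisms of a closed fiber then make $V$ stable under Hecke correspondences, and the Hecke orbit theorem gives Theorem \ref{thm:A} for fixed $p$. For Theorem \ref{thm:B} the arcs agree only to finite order, and we use Serre--Tate translations instead.
\item Finally, counterexamples with $p\to\infty$ would contradict the Ax--Schanuel theorem in characteristic zero.
\end{enumerate}

\subsection{Prior and related work}

In characteristic zero, the qualitative conjecture is a theorem of Richard--Yafaev \cite{RY} for Shimura varieties of abelian type. Freitag--Scanlon \cite{FS} obtained uniform bounds for isogeny classes of transcendental points in powers of the modular curve by differential algebra; see Pila--Scanlon \cite{PS} for developments. Our theorems are characteristic $p$ counterparts of these bounds. They say nothing about points over number fields or finite fields.

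In characteristic $p$, the closest work is \cite{LS}, which follows Shankar--Tsimerman's construction of abelian varieties isogenous to no Jacobian \cite{ST}. We borrow the degree argument of \cite{LS} in Lemma \ref{lem:HO}. Step 4 uses Chai's local stabilizer principle \cite{Ch}, and the Hecke orbit theorem of Chai--Oort and D'Addezio--van Hoften \cite{DvH}. The Zariski density in Step 1 follows van Hoften--Xiao \cite{vHX}. Section \ref{sec:ST} is modeled on the approach of Abramovich--Voloch to Mordell--Lang \cite{AV}. The use of complex functional transcendence in large characteristic appears in work of Urbanik and Yang; see \cite{UY}.

\subsection{Organization of the paper}

Section 2 introduces expansions and proves the monodromy statement. Section 3 studies expansions in families and sets up the induction. Sections 4 and 5 prove Theorems \ref{thm:A} and \ref{thm:B} with constants depending on $p$. Section 6 removes this dependence.

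\section{Setup}

The prime $p$ is fixed until Section \ref{sec:large}.

\subsection{Leaves, frames and expansions}

Let $\bX$ be a completely slope divisible, principally polarized $p$-divisible group of height $2g$ over $k$. There is one for each symmetric Newton polygon. Its leaf $\cC\subset\cA_k$ is smooth, locally closed and equidimensional \cite{Oo}.

A \emph{frame} at $y\in\cC$ is an isomorphism $\bX\to A_y[p^\infty]$ respecting polarizations up to $\Z_p^\times$, taken modulo scalars in $\Z_p^\times$. Let $\Gamma$ be the corresponding group of automorphisms of $\bX$ modulo scalars. Framed points form a pro-finite \'etale $\Gamma$-torsor $\Ig$ over the perfection of $\cC$ \cite[\S4.3]{CS}. Its finite quotients come from finite \'etale covers of $\cC$. The monodromy of this torsor is the \emph{Igusa monodromy}.

The group $\Gamma$ is a compact $p$-adic Lie group. Its Lie algebra $\mathfrak j$ is that of the group $J$ of self-quasi-isogenies of $\bX$ preserving the polarization. The group $J$ is a form of the Levi subgroup of $\Sp_{2g}$ defined by the slopes.

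Let $\mathrm{Spf}\,R$, with $R=k[[u_1,\dots,u_d]]$, be the universal polarized deformation space of $\bX$. By Serre--Tate theory, a framed point $\tilde y\in\Ig(k)$ gives an isomorphism
\[
\Theta(\tilde y,\cdot):\mathrm{Spf}\,R\longrightarrow\cA_k^{/y}.
\]
Let $s$ be a regular function on an affine open $\cA_0\subset\cA_k$ containing $y$. Its \emph{expansion} is
\[
s(\tilde y,u)=s(\Theta(\tilde y,u))\in R .
\]
The Serre--Tate theorem also applies over the base $\Ig$, so each coefficient of the expansion is a regular function on the part of $\Ig$ over $\cA_0$. In particular, each coefficient is a function on the perfection of some finite \'etale cover of $\cC\cap\cA_0$ in the tower.

\subsection{Monodromy}

We first recall a standard specialization lemma.

\begin{lemma}\label{lem:spec}
Let $\cV\to B$ be a smooth morphism of irreducible $k$-varieties with geometrically irreducible fibers. Consider a torsor on $\cV$ under a compact $\ell$-adic or $p$-adic Lie group. Over a dense open subset of $B$, the monodromy groups of all geometric fibers are conjugate to the monodromy group $\Delta$ of the geometric generic fiber.
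\end{lemma}

\begin{proof}
We may assume $B$ normal. At each finite level, the decomposition of the cover of the geometric generic fiber into components extends over a finite normal cover of $B$. So the monodromy of every fiber lies in a conjugate of $\Delta$. The Frattini subgroup of $\Delta$ is open, so equality can be tested at a single finite level. At that level it holds over a dense open subset, since geometric irreducibility spreads out.
\end{proof}

\begin{proposition}\label{prop:mono}
Let $Y\subset\cC_\Omega$ be a smooth, irreducible, locally closed subvariety of positive dimension which contains a point with big monodromy. Then the monodromy of $Y$ is open in $\Sp_{2g}(\Z_\ell)$ for every $\ell\neq p$, and its Igusa monodromy is open in $\Gamma$.
\end{proposition}

\begin{proof}
\emph{The $\ell$-adic monodromy.} Descend $Y$ and the given point to a finitely generated extension $K$ of $k$. The image of $\pi_1(Y_K)$ is Zariski dense in $\Sp_{2g}$ and normalizes the image of $\pi_1(Y)$. The latter image is therefore finite or Zariski dense.

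Suppose it is finite. By the Lang--N\'eron theorem, the generic abelian variety over $Y$ becomes isogenous, after a finite extension, to a constant one $A_0/\Omega$. So infinitely many $y\in Y(\Omega)$ admit an isogeny $A_0\to A_y$ of one fixed degree. But only finitely many kernels can occur. Indeed, the $p$-part of the kernel is determined by an element of the finitely generated $\Z_p$-module $\mathrm{Hom}(A_0[p^\infty],\bX_\Omega)$ modulo a fixed power of $p$. An abelian variety has finitely many principal polarizations up to isomorphism (Narasimhan--Nori), so this is a contradiction.

The image is thus Zariski dense. By Chevalley's theorem, a linear Lie algebra contains the derived algebra of its algebraic hull, so the image is open.

\emph{The derived part of the Igusa monodromy.} By Lemma \ref{lem:spec} we may specialize, and assume that $Y$ comes from a variety over $\F_q$ with Zariski dense geometric $\ell$-adic monodromy for some $\ell$. After a finite \'etale cover, we regard its Igusa monodromy as a subgroup $\Delta\subset J(\Q_p)$.

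The geometric monodromy group of the overconvergent $F$-isocrystal of the abelian scheme is $\Sp_{2g}$, by independence of monodromy groups \cite{Pal,DA20}. By \cite[Theorem 1.1.1]{DA23}, the monodromy group of the underlying convergent isocrystal is the stabilizer in $\Sp_{2g}$ of the slope filtration. The associated graded isocrystal therefore has the full Levi quotient as its monodromy group. Under Crew's correspondence between isoclinic $F$-isocrystals and $p$-adic representations, this says that $\Delta$ is Zariski dense in $J$; compare \cite[\S3]{vHX}. Hence $\mathrm{Lie}\,\Delta\supset[\mathfrak j,\mathfrak j]$.

\emph{The abelian part.} Let $\lambda_1,\dots,\lambda_r$ be the distinct slopes less than $1/2$. The determinant of the part of slope $\lambda_i$, Tate-twisted to slope zero, gives a character $\chi_i:\pi_1(Y_{\F_q})\to\Z_p^\times$. Up to inversion and finite order, these characters restrict on $\Delta$ to the reduced norms, which identify $\mathfrak j/[\mathfrak j,\mathfrak j]$ with $\Q_p^r$. We must show that the values of $(\log\chi_1,\dots,\log\chi_r)$ on the geometric fundamental group span $\Q_p^r$.

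Put $N=r^2$. The variety $Y^{N+1}$ has geometric $\ell$-adic monodromy group $\Sp_{2g}^{N+1}$. By Serre's theorem on Frobenius tori (see \cite[\S4.2]{DA20}), it has a point $(z_0,\dots,z_N)$ over some $\F_{q'}$ whose Frobenius eigenvalues generate a group of the maximal rank $(N+1)g+1$. Up to inversion and a power of $q'$, the value $\chi_i(\mathrm{Frob}_{z_j})$ is the product of the eigenvalues of slope $\lambda_i$ at $z_j$. So the $rN$ algebraic numbers
\[
\chi_i(\mathrm{Frob}_{z_j}\mathrm{Frob}_{z_0}^{-1})\in\Z_p^\times,\qquad 1\leq i\leq r,\quad 1\leq j\leq N,
\]
are multiplicatively independent. The elements $\mathrm{Frob}_{z_j}\mathrm{Frob}_{z_0}^{-1}$ are geometric.

An $r\times N$ matrix of $\Q$-linearly independent $p$-adic logarithms of algebraic numbers has rank at least $rN/(r+N)$; this is \cite[Th\'eor\`eme 2.1.p]{Wa}, see also \cite[Theorem 5.1]{Das}. Since $rN/(r+N)>r-1$, our matrix has rank $r$.
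\end{proof}

\section{Expansions in families}

\begin{defn}
A \emph{good family} of dimension $e\geq1$ consists of the following data.
\begin{enumerate}
\item An irreducible affine $k$-variety $B$, an affine open $\cA_0\subset\cA_k$, and a locally closed subvariety $\cV\subset B\times(\cC\cap\cA_0)$. The map $\cV\to B$ is smooth and surjective, with geometrically irreducible fibers of dimension $e$.
\item A finite-dimensional subspace $L\subset\cO(\cA_0)$, such that $\cV$ is open in the subscheme of $B\times\cA_0$ defined by some elements of $\cO(B)\otimes L$.
\item An open normal subgroup $\Gamma'\subset\Gamma$ contained in the Igusa monodromy of the geometric generic fiber. The pullback of $\Ig/\Gamma'$ to $\cV$ is a disjoint union $\cV_1\sqcup\dots\sqcup\cV_\kappa$ of covers with geometrically irreducible fibers over $B$.
\end{enumerate}
We write $\cV^m$ for the $m$-th fiber power over $B$. It is irreducible.
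\end{defn}

The following proposition is the source of uniformity. It controls expansions to infinite order by a single Zariski open condition.

\begin{proposition}\label{prop:key}
For every good family there are an integer $m\geq1$ and a nonempty open $U\subset\cV^m$ with the following property. Let $(b;y_1,\dots,y_m)\in U(k)$, and let $\tilde y_1,\dots,\tilde y_m$ be frames lying over the same fiber $(\cV_a)_b$. Then for every framed $k$-point $\tilde y$ over $(\cV_a)_b$ there are $r_1,\dots,r_m\in R$ such that
\[
s(\tilde y,u)=\sum_{i=1}^m r_i(u)\,s(\tilde y_i,u)\qquad\text{for all }s\in L .
\]
\end{proposition}

\begin{proof}
We may fix $a$, since at the end we can take a common $m$ and intersect the open sets. A framed point $\tilde y$ defines an element $\mathrm{ev}_{\tilde y}$ of the finite free $R$-module $P=\mathrm{Hom}_k(L,R)$. For $b\in B(k)$, let $E_b\subset P$ be the submodule generated by all $\mathrm{ev}_{\tilde y}$ with $\tilde y$ over $(\cV_a)_b$. For a tuple of such framed points, let $E\subset E_b$ be the submodule which they generate. We want $E=E_b$.

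Choose a basis of $P$. Order the monomials $\mu_1<\mu_2<\cdots$ of $P$ by degree and then lexicographically, compatibly with multiplication by the $u_i$. The \emph{initial monomial} of a nonzero element is the smallest one occurring in it. Let $P_j$ be the submodule of elements involving none of $\mu_1,\dots,\mu_j$. Then $\dim(E+P_j)/P_j$ is the number of initial monomials of $E$ among $\mu_1,\dots,\mu_j$. Put
\[
h(j)=\max_{b\in B(k)}\dim\,(E_b+P_j)/P_j .
\]

We claim that for $m\geq j$ there is a nonempty open $U_{j,m}\subset\cV^m$ over which $\dim(E+P_j)/P_j=h(j)$, for all choices of frames over $\cV_a$. This dimension is the rank of a matrix involving finitely many coefficients of expansions. These are functions on the perfection of the cover $\cV''\to\cV_a$ attached to an open normal subgroup $\Gamma''\subset\Gamma'$. By condition 3, the generic fiber of $\cV''\to B$ is geometrically irreducible, so $(\cV'')^m$ is irreducible. The maximal rank on it is $h(j)$, because $m\geq j\geq h(j)$. The locus of smaller rank is a proper closed subset, and so is its image under the finite map to $\cV^m$. This proves the claim.

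Let $\mathcal I=\{\mu_j:h(j)>h(j-1)\}$. For a tuple in $U_{1,m}\cap\dots\cap U_{m,m}$, the initial monomials of $E$ among $\mu_1,\dots,\mu_m$ are exactly those in $\mathcal I$. As $m$ is arbitrary, $\mathcal I$ is stable under multiplication by the $u_i$, and it contains exactly $h(j)$ of the first $j$ monomials. By Dickson's lemma, we can choose $m$ so that $\mathcal I$ is generated by its members among $\mu_1,\dots,\mu_m$.

Set $U=U_{1,m}\cap\dots\cap U_{m,m}$. For a tuple in $U$, every member of $\mathcal I$ is an initial monomial of $E$. Hence, for \emph{every} $j$,
\[
\dim\,(E+P_j)/P_j\ \geq\ h(j)\ \geq\ \dim\,(E_b+P_j)/P_j .
\]
So $E+P_j=E_b+P_j$ for all $j$, and $E=E_b$ by Krull's intersection theorem.
\end{proof}

We now set up the induction used for both theorems. Fix a class $\mathcal S$ of subsets $\Sigma\subset\cC(\Omega)$, with $\Omega$ varying, all of whose points have big monodromy. Consider the statement:

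\begin{quote}
$\mathrm P(e)$: for every $k$-scheme $B$ of finite type and every constructible $\cW\subset B\times\cC$ with fibers of dimension at most $e$, the number $\#(\cW_b\cap\Sigma)$ is bounded independently of $\Omega$, $b\in B(\Omega)$ and $\Sigma\in\mathcal S$.
\end{quote}

The statement $\mathrm P(0)$ is clear.

\begin{lemma}\label{lem:ind}
Suppose that $\mathrm P(e-1)$ holds and $\mathrm P(e)$ fails. Then there is a good family of dimension $e$, with $m$ and $U$ as in Proposition \ref{prop:key}, having the following property. For every $N\geq m$ there are $\Sigma\in\mathcal S$ and $(b;y_1,\dots,y_N)\in\cV^N(\Omega)$ such that all $y_i$ lie in $\Sigma$ and all subtuples of length $m$ lie in $U$.
\end{lemma}

\begin{proof}
Take a counterexample $\cW$ to $\mathrm P(e)$ with $B$ integral and $\dim B$ minimal. By minimality, it remains a counterexample over every nonempty open subset of $B$, and hence after every dominant, generically finite base change.

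After such a base change, $\cW$ is the union of a family with fibers of dimension less than $e$ and finitely many families satisfying conditions 1 and 2. One of the latter, say $\cV$, is a counterexample, again over every nonempty open subset of $B$. Thus, over each such open subset, some fiber contains a point with big monodromy. By Lemma \ref{lem:spec} and Proposition \ref{prop:mono}, the geometric generic fiber has open Igusa monodromy. A further base change gives condition 3.

Let $U'_N\subset\cV^N$ be the nonempty open set of tuples whose subtuples of length $m$ all lie in $U$. Let $U'_i\subset\cV^i$ be its image under projection to the first $i$ factors; it is open. Shrink $B$ so that $U'_0=B$.

Suppose that no tuple as in the statement exists. Given $b$ and $\Sigma$, choose a tuple of points of $\cV_b\cap\Sigma$ lying in $U'_i$, with $i$ maximal. Then $i<N$, and $\cV_b\cap\Sigma$ lies in a fiber of
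\[
(U'_i\times_B\cV)\smallsetminus U'_{i+1}\longrightarrow U'_i .
\]
These fibers have dimension less than $e$. So $\mathrm P(e-1)$ bounds $\#(\cV_b\cap\Sigma)$, a contradiction.
\end{proof}

\section{Stability under Hecke, and Theorem \ref{thm:A} for fixed $p$}

\subsection{Hecke stable subvarieties}

The Hecke orbit theorem states that a nonempty closed subset of $\cC$ which is stable under all prime-to-$p$ Hecke correspondences equals $\cC$. See \cite[Theorem I]{DvH} and the remarks following it, which cover $p=2$ in the Siegel case. We need a small variant.

\begin{lemma}\label{lem:HO}
Let $Y\subset\cC_\Omega$ be closed and irreducible. If $Y$ is stable under the correspondences coming from $\Sp_{2g}(\Q_\ell)$ for every $\ell\neq p$, then $\dim Y=\dim\cC$.
\end{lemma}

\begin{proof}
Spread $Y$ out by taking its closure over a $k$-variety. The correspondences are finite \'etale, so this closure is stable under all of them. Passing to a general closed fiber, we may assume that $Y$ is equidimensional and defined over some $\F_q$.

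Let $\mathsf K\subset\GSp_{2g}(\mathbb A_f^p)$ be the level subgroup, and let $\widehat Y$ be the preimage of $Y$ in the prime-to-$p$ tower. It is stable under $\mathsf K\cdot\Sp_{2g}(\mathbb A_f^p)$. For every $h\in\GSp_{2g}(\mathbb A_f^p)$ this group contains $\mathsf K_h=h\mathsf Kh^{-1}$. So the Hecke translate $\tau_h(Y)$ is isomorphic to $\widehat Y/\mathsf K_h$, compatibly with Hodge bundles.

By unimodularity, $\widehat Y/(\mathsf K\cap\mathsf K_h)$ covers $Y$ and $\widehat Y/\mathsf K_h$ with the same degree. Therefore $\tau_h(Y)$ and $Y$ have the same degree in the minimal compactification, as in \cite[\S3]{LS}. All $\tau_h(Y)$ are defined over $\F_q$, so there are only finitely many of them. Their union is closed and Hecke stable, hence equals $\cC$.
\end{proof}

\begin{proposition}\label{prop:leaf}
Let $\mathcal S$ be the class of orbits $H(x)$ of points $x\in\cC(\Omega)$ with big monodromy. Then $\mathrm P(e)$ holds for all $e<\dim\cC$.
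\end{proposition}

\begin{proof}
Suppose not, and take $e$ minimal. Apply Lemma \ref{lem:ind} with $N=m\kappa$. Choose a smooth irreducible $k$-variety $X$, with function field $K\subset\Omega$, over which $(b;y_1,\dots,y_N)$ and prime-to-$p$ isogenies between the $A_{y_i}$ are defined. Shrink $X$ so that all subtuples of length $m$ map $X$ into $U$.

Let $Y$ be the closure of $\cV_b$ in $\cC_K$, and fix a prime $\ell\neq p$. We show that $Y$ is stable under $\Sp_{2g}(\Q_\ell)$. As $\ell$ is arbitrary and $\dim Y=e<\dim\cC$, this will contradict Lemma \ref{lem:HO}.

\emph{Moving the arc.} Descend the data to a finite field. The $\ell$-adic monodromy of $X$ contains an open subgroup of $\Sp_{2g}(\Z_\ell)$. By Chebotarev's theorem, there is therefore a point $o\in X(k)$ whose Frobenius $\pi$ has $2g$ distinct eigenvalues in $\Q_\ell$. Choose an arc $\mathrm{Spec}\,k[[t]]\to X$ centered at $o$ which induces an embedding $K\hookrightarrow k((t))$; it suffices to send local coordinates to algebraically independent series. We may check stability over an algebraic closure $\Omega'$ of $k((t))$.

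Choose a frame at $y_1(o)$ and transport it to the $y_i(o)$ by the isogenies. These isogenies identify the $p$-divisible groups over $k[[t]]$. So there is a single arc $\xi:R\to k[[t]]$ with
\[
y_i=\Theta(\tilde y_i,\xi)\qquad\text{for all }i .
\]
After renumbering, $\tilde y_1,\dots,\tilde y_m$ lie over the same $(\cV_a)_{b(o)}$. The equations of $\cV$ pull back along $b$ to elements of $k[[t]]\otimes L$ which vanish on these $m$ arcs. Substituting $u=\xi$ in Proposition \ref{prop:key}, we see that they vanish on $\Theta(\tilde y,\xi)$ for every $\tilde y$ over $(\cV_a)_{b(o)}$. In particular,
\begin{equation}\label{eq:move}
\big(b,\Theta(\tilde y_1j,\xi)\big)\in\cV(k[[t]])\qquad\text{for all }j\in\Gamma'.
\end{equation}

\emph{An endomorphism of the closed fiber.} Put $A_0=A_{y_1(o)}$. Real Frobenius eigenvalues have even multiplicity, so $\Q[\pi]$ is a product of CM fields, in which $\ell$ splits completely. In one factor, let $\alpha$ generate a power of a prime above $\ell$. Let $\gamma\in\Q[\pi]$ be $\alpha/\bar\alpha$ in this factor and $1$ in the others. It is an $\ell$-unit and preserves the polarization. After replacing $\gamma$ by a power, we may assume that it lies in $\End(A_0)[1/\ell]^\times$, acts trivially on the prime-to-$\ell$ part of $A_0[n]$, and has image in $\Gamma'$.

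Consider the tower of symplectic trivializations of the $\ell$-adic Tate module, on which $\Sp_{2g}(\Q_\ell)$ acts. Lift $y_1$ to a $k[[t]]$-point $\hat y$ of it. Through $\hat y$, the element $\gamma$ defines $h\in\Sp_{2g}(\Q_\ell)$, which has an eigenvalue that is not a unit. For $r\in\Z$, let $z_r\in H(y_1)$ be the image of $\hat yh^r$.

The quasi-isogeny $\gamma^r$ identifies the closed fiber of $z_r$ with $y_1(o)$, and $z_r$ has the same $p$-divisible group as $y_1$. So $z_r=\Theta(\tilde y_1\gamma^{\pm r},\xi)$, the sign depending on conventions. By \eqref{eq:move}, all $z_r$ lie in $Y(\Omega')$. They are pairwise distinct, since $\End(A_{y_1})=\Z$ and no nonzero power of $h$ lies in a compact subgroup. By $\mathrm P(e-1)$, they are Zariski dense in $Y_{\Omega'}$.

\emph{Stability.} By Proposition \ref{prop:mono}, the preimage $\widehat Y$ of $Y_{\Omega'}$ in the tower has finitely many irreducible components. Let $Z\subset\widehat Y$ be the closure of $\{\hat yh^r:r\in\Z\}$. It maps onto $Y_{\Omega'}$, so it contains a component of $\widehat Y$. The components which it contains are exactly its irreducible closed subsets of dimension $e$, so $h$ permutes them. Thus a positive power of $h$ fixes some component $\widehat Y_0$.

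The stabilizer of $\widehat Y_0$ in $\Sp_{2g}(\Q_\ell)$ is therefore unbounded. It is also open, by Proposition \ref{prop:mono}. By a theorem of Tits \cite{Pr}, every proper open subgroup of $\Sp_{2g}(\Q_\ell)$ is bounded. So the stabilizer is the whole group, and $Y$ is stable.
\end{proof}

\subsection{Passage to arbitrary leaves}

The leaf $\cC(x)$ need not be defined over $k$, and leaves vary in continuous families. We reduce to the finitely many leaves above, one for each Newton polygon.

\begin{proof}[Proof of Theorem \ref{thm:A} for fixed $p$]
Fix the Newton polygon of $x$, and a group $\bX$ with this polygon. Let $Q$ be the scheme of pairs $(i,G)$, where $i\leq i_0$ and $G\subset\bX[p^i]$ is a Lagrangian subgroup scheme. By the product structure of Newton strata \cite[Theorem 5.3]{Oo}, \cite{Ma}, we can choose $i_0$ so that every geometric point of the stratum has the form $A_z/G$, with $z$ a framed point of $\cC$. This quotient depends on the frame only modulo an open normal subgroup $\Gamma_0\subset\Gamma$. After perfection we obtain a morphism
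\[
\varpi:(\Ig/\Gamma_0)\times Q\longrightarrow\cA_k .
\]

Write $x=\varpi(\tilde z,G)$. The point $z$ has big monodromy. The map $\varpi(\cdot,G)$ has image $\cC(x)$. Its fibers are finite, by the count of kernels in the proof of Proposition \ref{prop:mono}, applied to the complementary isogenies.

Let $W\subset\cC_\Omega$ be the image of $\varpi(\cdot,G)^{-1}(V)$. Then
\[
\dim W=\dim\big(V\cap\cC(x)\big)<\dim\cC(x)=\dim\cC .
\]
As $G$ and the equations of $V$ vary, these sets $W$ are fibers of one constructible family over $k$. Prime-to-$p$ isogenies commute with taking the quotient by $G$, so each point of $H(x)$ has the form $\varpi(\tilde w,G)$ with $w\in H(z)$. Hence
\[
\#\big(V\cap H(x)\big)\leq[\Gamma:\Gamma_0]\cdot\#\big(W\cap H(z)\big),
\]
which is bounded by Proposition \ref{prop:leaf}.
\end{proof}

\section{Serre--Tate translations, and Theorem \ref{thm:B} for fixed $p$}\label{sec:ST}

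Now let $\bX$ be ordinary. Then $T=\mathrm{Spf}\,R$ is a formal torus \cite{Ka}, whose group law we write additively. Its cocharacter lattice $S$ consists of the symmetric $g\times g$ matrices over $\Z_p$. The group $\Gamma$ acts linearly on $S$, with $\Theta(\tilde yj,\xi)=\Theta(\tilde y,j\xi)$. Every open subgroup of $\Gamma$ acts nontrivially and absolutely irreducibly on $S\otimes\Q_p$.

The scheme $\Ig$ is the perfection of the pro-\'etale tower $\Ig^{\mathrm{et}}$ which trivializes the \'etale and multiplicative parts of the $p$-divisible group. Let $O$ be a local Artin $k$-algebra and let $\xi\in T(O)$. The Baer sum of the universal extension over $\Ig^{\mathrm{et}}$ with the extension $\xi$ is a deformation of the former. By the Serre--Tate theorem, it defines a morphism
\[
\mathrm{tr}_\xi:\Ig^{\mathrm{et}}\times\mathrm{Spec}\,O\longrightarrow\cA_k .
\]
Identify the completion of $\Ig^{\mathrm{et}}$ at $\tilde y$ with $T$. On this completion, $\mathrm{tr}_\xi$ is the map $z\mapsto\Theta(\tilde y,z+\xi)$.

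\begin{lemma}\label{lem:arcs}
Let $x$ be ordinary with big monodromy, and let $y_1,\dots,y_N\in I(x)$ be primitive. Let $X$ be any sufficiently small smooth model of $K=k(y_1,\dots,y_N)$. There is an arc $\mathrm{Spec}\,k[[t]]\to X$, inducing an embedding of $K$, with the following properties.
\begin{enumerate}
\item Each $y_i$ has nonzero derivative at $t=0$.
\item The Serre--Tate coordinates of all the $y_i$ lie in one free $\Z_p$-submodule $\Lambda\subset1+tk[[t]]$ of rank at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $K\subset K_x$, no $y_i$ is defined over $K^p$. So the differentials $dy_i$ are nonzero. Choose a general point of $X$ and a tangent vector killed by none of them. Extend this vector to an arc with algebraically independent coordinates. This gives the first property.

Isogenies between the $A_{y_i}$ are defined over a finite separable extension of $K$. After shrinking $X$, they are defined over an \'etale cover, and so over $k[[t]]$. By functoriality \cite[Theorem 2.1]{Ka}, the $\Z_p$-modules spanned by the coordinates of the different $y_i$ are commensurable. Let $\Lambda$ be their common saturation. It has rank at most $d$, and it is free because $1+tk[[t]]$ is torsion-free and $p$-adically separated.
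\end{proof}

Theorem \ref{thm:B} for fixed $p$ follows from the case $e=d-1$ of the next result.

\begin{proposition}
Let $\mathcal S$ be the class of sets of primitive points of $I(x)$, for $x$ ordinary with big monodromy. Then $\mathrm P(e)$ holds for all $e<d$.
\end{proposition}

\begin{proof}
Suppose not. Take $e$ minimal, and take the good family of Lemma \ref{lem:ind}. The span of the elements $j-1$, $j\in\Gamma'$, is a nonzero ideal in the span of $\Gamma'$ in $\End(S)$. By Burnside's theorem there is an integer $\nu\geq0$ with
\begin{equation}\label{eq:burnside}
p^\nu\End(S)\subset\sum_{j\in\Gamma'}\Z_p\,(j-1).
\end{equation}
Put $r=\nu+1$, $O=k[t]/(t^{p^r})$ and $N=m\kappa p^{rd^2}$. Let $y_1,\dots,y_N$ be given by Lemma \ref{lem:ind}.

We apply Lemma \ref{lem:arcs}, taking $X$ small enough for two further conditions to hold. First, at every $k$-point of $X$ the tuple lifts to a point of $\cV^N$ whose subtuples of length $m$ lie in $U$. This is possible because the liftable tuples form a constructible set. Second, evaluation $L\otimes\cO_X\to\cO_X^m$ at any $m$ of the $y_i$ has constant rank. Let $o$ be the center of the arc, and let $(b_0;y_1(o),\dots,y_N(o))$ be such a lift.

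Choose frames, and write $y_i=\Theta(\tilde y_i,\xi_i)$ with $\xi_i\in S\otimes\Lambda$. This module has at most $p^{rd^2}$ classes modulo $p^r$, and elements in the same class have the same image in $T(O)$. After renumbering, we may therefore assume that $\xi_1,\dots,\xi_m$ have the same image $\xi\in T(O)$, and that $\tilde y_1,\dots,\tilde y_m$ lie over the same $(\cV_a)_{b_0}$.

Put $Y=\cV_{b_0}$. Let $\mathfrak I\subset k[[t]]\otimes L$ consist of the functions vanishing on the arcs $y_1,\dots,y_m$. By the constant rank condition, its reduction modulo $t$ consists of all functions in $L$ vanishing at $y_1(o),\dots,y_m(o)$. These include the equations of $Y$, and they all vanish on $Y$ by Proposition \ref{prop:key} at $u=0$. So they define the scheme $Y$ near $y_1(o)$.

By Proposition \ref{prop:key} at $u=\xi$, every $F\in\mathfrak I$ vanishes on the $O$-point $\Theta(\tilde y,\xi)$, for every framed $k$-point $\tilde y$ over $(\cV_a)_{b_0}$. The finite levels of the \'etale tower over $(\cV_a)_{b_0}$ are reduced. Hence $F\circ\mathrm{tr}_\xi$ vanishes identically on the product of this tower with $\mathrm{Spec}\,O$.

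Use $\tilde y_1$ to identify the completion of $\cA_k$ at $y_1(o)$ with $T$. Let $\mathfrak Y\subset T$ be the completion of $Y$, and let $\mathfrak Z\subset T_O$ be defined by $\mathfrak I$. Completing the identity above at $\tilde y_1j$ gives
\[
j\xi+\mathfrak Y_O\subset\mathfrak Z\qquad\text{for all }j\in\Gamma'.
\]
The left side is flat over $O$, and both sides have special fiber $\mathfrak Y$. So each inclusion is an equality. Thus translation by $(j-1)\xi$ preserves $\mathfrak Y_O$.

The stabilizer of $\mathfrak Y_O$ is a subgroup of $T(O)$, and so a $\Z_p$-submodule, as $T(O)$ is killed by $p^r$. It is contained in $\mathfrak Y(O)$, because $\mathfrak Y$ contains the origin. By \eqref{eq:burnside},
\[
p^\nu\phi(\xi)\in\mathfrak Y(O)\qquad\text{for all }\phi\in\End(S).
\]
Some coordinate of $\xi$ has the form $1+ct+\cdots$ with $c\neq0$. For each $i$ we therefore obtain a point of $\mathfrak Y(O)$ whose $i$-th coordinate is $1+c^{p^\nu}t^{p^\nu}+\cdots$ and whose other coordinates are $1$. Since $t^{p^\nu}\neq0$ in $O$, all first partial derivatives of every equation of $\mathfrak Y$ vanish at the origin. But $Y$ is smooth of dimension $e<d$. This is a contradiction.
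\end{proof}

\section{Large characteristic}\label{sec:large}

The following proposition leaves only finitely many primes. Together with Sections 4 and 5, it completes the proofs of Theorems \ref{thm:A} and \ref{thm:B}. Note that $\dim V<d$ in Theorem \ref{thm:A}, since a leaf meets every component of $\cA_\Omega$.

\begin{proposition}\label{prop:large}
For every $\delta$ there are $p_0$ and $C$ such that the following holds when $p>p_0$. Let $V\subset\cA_\Omega$ have complexity at most $\delta$ and dimension less than $d$, and let $x$ have big monodromy. Then:
\begin{enumerate}
\item $V$ contains at most $C$ points of $H(x)$;
\item if $x$ is ordinary, $V$ contains at most $C$ primitive points of $I(x)$.
\end{enumerate}
\end{proposition}

We use the following consequence of the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT}. Let $\tau$ be a nonconstant holomorphic map from a disc to the $N$-th power of Siegel space, and let $y$ be its projection to $\cA^N(\mathbb C)$. Take the Zariski closure of the image of $\tau$ in the compact dual, and that of the image of $y$ in $\cA^N_{\mathbb C}$. If their dimensions add up to at most $Nd$, then the image of $y$ lies in a proper weakly special subvariety.

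\begin{proof}
A subset of complexity at most $\delta$ is specified by at most $\beta$ coefficients, with $\beta$ independent of $p$. Put $N=\beta+d$. The tuples lying on a common such subset of dimension less than $d$ form a constructible set $\cW\subset\cA^N$ over $\Z[1/n]$, and
\begin{equation}\label{eq:dim}
\dim\cW_\Q\leq\beta+N(d-1)=Nd-d .
\end{equation}

Suppose that one of the two assertions fails. Then there is a sequence of examples in which both $p$ and the number of points tend to infinity. For $D<p$, the number of points joined to a given one by an isogeny of degree at most $D$ is bounded independently of $p$. So in each example we can select points $y_1,\dots,y_N$ such that the least degree of an isogeny between any two of them tends to infinity along the sequence.

As in the first paragraph of the proof of Lemma \ref{lem:arcs}, embed $k(y_1,\dots,y_N)$ in $k((t))$ so that every $y_i$ has nonzero derivative. Each $H^1_{\mathrm{dR}}(A_{y_i})$ then has a basis $\omega_1,\dots,\omega_g,\eta_1,\dots,\eta_g$, with the $\omega_a$ spanning the Hodge filtration, of the following kind.
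\begin{itemize}
\item In case 1, the matrix of the Gauss--Manin connection $\nabla=\nabla_{d/dt}$ is independent of $i$. Here we transport a basis by the prime-to-$p$ isogenies.
\item In case 2, $\nabla\eta_a=0$ and $\nabla\omega_a=\sum_b\theta^{(i)}_{ab}\eta_b$, where the $\theta^{(i)}_{ab}$ are the logarithmic derivatives of the Serre--Tate coordinates \cite[\S\S3--4]{Ka}. By Lemma \ref{lem:arcs}, all $\theta^{(i)}_{ab}$ are $\F_p$-linear combinations of the same $d$ elements.
\end{itemize}

These data pass to a nonprincipal ultraproduct of the differential fields $k((t))$, which has characteristic zero. They are defined over a finitely generated differential subfield. By Seidenberg's theorem \cite{Se}, this subfield embeds in the field of meromorphic functions on a disc. After shrinking the disc, we obtain nonconstant holomorphic maps $y_1,\dots,y_N$ to $\cA(\mathbb C)$, with connection matrices of the same kind. By \eqref{eq:dim}, the Zariski closure of the image of $y=(y_i)$ has dimension at most $Nd-d$.

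Lift $y$ to period maps $\tau=(\tau_i)$, regarded as maps to the Grassmannian of $g$-planes in $\mathbb C^{2g}$. In case 1, each $\tau_i$ is a translate of $\tau_1$ by a constant matrix. In case 2, after a constant change of basis, $\tau_i$ is the graph of the matrix $(\int\theta^{(i)}_{ab})$. All entries of these matrices are constant linear combinations of the same $d$ functions. In either case, the Zariski closure of the image of $\tau$ has dimension at most $d$.

By Ax--Schanuel, the image of $y$ lies in a proper weakly special subvariety. The group $\mathrm{PGSp}_{2g}$ is simple, all its automorphisms are inner, and no $y_i$ is constant. So by Goursat's lemma, either some pair $(y_i,y_j)$ with $i\neq j$ lies on a Hecke correspondence, or some $y_i$ lies on a proper special subvariety. After taking the union of its Galois conjugates, either condition is defined over $\Q$. It therefore holds modulo $p$ for infinitely many members of our sequence.

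The first condition contradicts the choice of the $y_i$. For the second, a proper special subvariety is the image of a Shimura variety whose $\ell$-adic monodromy lies in an algebraic subgroup of $\GSp_{2g}$ not containing $\Sp_{2g}$. This remains true on a smooth integral model, after inverting finitely many primes. So for large $p$ its reduction contains no point with big monodromy. This contradiction completes the proof.
\end{proof}

\end{document}
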